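\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Special Lagrangian Torus Fibrations of Calabi-Yau Hypersurfaces
in Toric Varieties for a Taming Form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zharkov showed that a Calabi-Yau hypersurface in a smooth toric variety, close to the large complex structure limit, is fibered by tori over a sphere. We construct such a fibration, in every dimension, for which the imaginary part of the holomorphic volume form and a smooth closed $2$-form $\omega$ vanish on all fibers, the singular ones included. The form $\omega$ lies in a prescribed ambient K\"ahler class, tames the complex structure outside a subvariety of complex codimension two, and is of type $(1,1)$ up to an arbitrarily small relative error. The monodromy acts by translations of the fibers. In a variant of the construction $\omega$ equals the Ricci-flat form on all but an arbitrarily small fraction of the volume.
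\end{abstract}

\section{Introduction}

The conjecture of Strominger, Yau and Zaslow \cite{SYZ} asks for a fibration of a nearly degenerate Calabi-Yau manifold by special Lagrangian tori, some of them singular. Two closed forms have to vanish on the fibers: the K\"ahler form, and the imaginary part of the holomorphic volume form $\Omega$. For anticanonical hypersurfaces in smooth toric Fano varieties, Zharkov \cite[Corollary 3.6]{Z} constructed a topological torus fibration over a sphere. He obtained the two vanishing conditions on separate pieces of an auxiliary hypersurface, and he named the patching of the volume forms as an obstacle to going further.

Later work went in two directions. One produces topological or Lagrangian fibrations, with no condition on $\Omega$; see \cite{G2,R1,HZ,CM,EM,FP}. The other produces special Lagrangian tori on a part of the manifold. Ruan \cite{R2} did this for toric K\"ahler metrics, away from a neighborhood of the expected singular fibers. For the Ricci-flat metric, the work of Li \cite{L1,L2} and of Blum and Liu \cite{BL} gives a special Lagrangian fibration on an open set of nearly full volume, for any polarized maximal degeneration. Local special Lagrangian models with singular fibers were found in \cite{HL,Go,G3,J}.

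We obtain both vanishing conditions on the whole hypersurface, in every dimension $n$. Let $X$ be a regular anticanonical hypersurface close to the toric boundary, and let $\Gamma\subset X$ be its intersection with the toric strata of codimension two. Our main result, Theorem \ref{main}, gives a continuous map $\pi:X\to S^n$ with generic fiber $T^n$ and a smooth closed $2$-form $\omega$ such that
$$\omega=0\quad\text{and}\quad\im\Omega=0\quad\text{on every fiber of }\pi .$$
Here $\Omega$ is the holomorphic volume form of $X$ itself. The fibers are smooth outside $\Gamma$, and outside $\Gamma$ the form $\omega$ is symplectic and tames the complex structure. Its class is the restriction of any given K\"ahler class of the toric variety. In Theorem \ref{ricci} we arrange instead that $\omega$ is the Ricci-flat form on nearly all of the volume. For these hypersurfaces, a special Lagrangian fibration of Li's generic region thus extends over all of $X$ once the $2$-form is changed on the remainder.

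This falls short of a special Lagrangian fibration for a K\"ahler metric in two respects. The form $\omega$ degenerates along $\Gamma$. And over a small part of the sphere it is of type $(1,1)$ only up to an error, which tends to zero like a power of the degeneration parameter. We do not remove either defect.

An example shows where they come from. Consider the hypersurface
$$xy=\e g(z),\qquad z\in(\C^*)^{n-1},$$
with the potential $|x|^{2q}+|y|^{2q}+\sum(\log|z_l|)^2$. The circle acting on $x$ and $y$ with opposite weights preserves all the data. Invariant special Lagrangians correspond to special Lagrangians in the reduced spaces, which are copies of $(\C^*)^{n-1}$. At the critical level of the moment map the reduced potential is $\sum(\log|z_l|)^2+2|\e g|^q$. For $q=1$ it is singular along $g=0$. For large $q$ it is a small and several times differentiable perturbation of a flat potential, and the same holds uniformly at all levels. The implicit function theorem then foliates every reduced space by tori, and their preimages include the singular fibers. The price is that the metric degenerates along $x=y=0$.

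A compact hypersurface is covered by pieces of this kind, with tori of various dimensions acting, but the holomorphic actions do not agree on overlaps. We pass from one to another by holomorphic maps which depend on a parameter, and we let the parameter be a function of the moment map. Each fiber is then moved by a single holomorphic map, so that the condition on $\Omega$ can be kept exactly. The total map is only a diffeomorphism, and this produces the small $(2,0)$ part of $\omega$.

Several ingredients are borrowed. Reduction of special Lagrangians by a torus is used in \cite{Go,G3}. The singular reduced forms of conic bundles are studied in \cite{AAK}, and level sets like ours serve as local models in \cite{R2}. The auxiliary hypersurface with cut-off coefficients is Zharkov's idea. We also use Moser's method \cite{Mo} and McLean's deformation theory \cite{Mc}.

Section 2 introduces the hypersurfaces and a degenerate toric metric. The fibration is constructed in section 3. Section 4 treats the monodromy and section 5 the Ricci-flat metric.

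\section{Hypersurfaces in toric varieties}

Let $Y$ be a smooth projective toric variety of dimension $N=n+1\geq2$, with homogeneous coordinates $\zeta_i$. Fix a K\"ahler class on $Y$ and let
$$P=\{p\in\R^N:\ \ell_i(p)\geq0\text{ for all }i\}$$
be its moment polytope. The linear part $\nu_i$ of $\ell_i$ is the primitive generator of the $i$-th ray of the fan. After rescaling the class we may assume that $\ell_i\leq1/2$ on $P$.

By a {\it simplex} we mean a nonempty set $\sigma$ of indices whose facets have a common point. For each simplex $\sigma$, say with $k$ elements, fix a vertex of the corresponding face of $P$. The affine chart at this vertex gives coordinates
$$(x,z)\in\C^\sigma\times(\C^*)^{N-k}$$
near the orbit of $\sigma$. The $z_l$ and the ratios $x_j/\zeta_j$ are Laurent monomials in the $\zeta_i$ with $i\notin\sigma$. Put $w=\prod_{j\in\sigma}x_j$. Let $\TT^\sigma$ be the $k$-dimensional compact torus rotating the $x_j$, and let $T^\sigma\subset\TT^\sigma$ be the subtorus preserving $w$.

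Let $f_t$ be an anticanonical section whose coefficients are Laurent polynomials in $t$. They may be constant. We study the hypersurfaces
$$X=\Big\{\prod\zeta_i=\e f_t\Big\}.$$
Put $W=\prod\zeta_i/f_t$. In the chart of $\sigma$ we have $W=w/F(x,z)$ with $F$ a regular function. We assume that $f_t$ is {\it regular}: for large $|t|$ and every $\sigma$, the function $F_\sigma(z)=F(0,z)$ and its first derivatives have no common zero. If $-K_Y$ is globally generated, a general section is regular. The Nullstellensatz over $\C(t)$ gives Laurent polynomials $\alpha_0,\alpha_l$ in $z$, with coefficients rational in $t$, such that
\begin{equation}\label{null}
\alpha_0F_\sigma-\sum_l\alpha_l\,z_l\frac{\partial F_\sigma}{\partial z_l}=1 .
\end{equation}
Let $\Theta$ be the standard invariant $N$-form on $(\C^*)^N$. Up to a constant, the holomorphic volume form $\Omega$ of $X$ is $\Theta/d\log W$.

We now define the metric. Put $L=\log|t|$ and $q=5N$. For a small $\delta>0$, to be fixed in section 3, let
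$$h(\ell)=\ell^{1/2q}(\ell+\delta)^L .$$
A vector field is called {\it logarithmic} if it is a combination of the generators of $(\C^*)^N$. We measure it by the size of its coefficients.

\begin{lemma}\label{metric}
Every $y\in Y$ has homogeneous coordinates with $|\zeta_i|=h(\ell_i(p))$ for a unique $p=\mu(y)\in P$. The map $\mu$ is smooth. The form $\omega_0=\sum dp_l\wedge d\theta_l$, where the $\theta_l$ are the angles on $(\C^*)^N$, extends to a smooth closed semipositive $(1,1)$-form on $Y$ in the class of $P$. Along the orbit of $\sigma$ its kernel is spanned over $\C$ by the $\partial/\partial x_j$, $j\in\sigma$.

Put $|v|^2=\omega_0(v,Jv)$. With $C$ independent of large $L$, we have $|d\mu(v)|\leq C|v|$, and a logarithmic vector with coefficients at most $1$ has length at most $C$. Multiplication by $e^\psi$, $\psi\in\C^N$, changes $\mu$ by at most $C|\psi|/L$.
\end{lemma}
\begin{proof}
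Let $G$ be a function on $P$ with gradient $\sum\nu_i\log h(\ell_i)$. Then $qG$ is Guillemin's potential $\frac12\sum\ell_i\log\ell_i$ plus a convex function which is smooth on $P$. It is therefore the symplectic potential of a toric K\"ahler form $\omega'$ with moment polytope $P$, see \cite{Gu,Ab}. Our $\mu$ is the moment map of $\omega'$ composed with the power map $y\mapsto y^q$, and $q\omega_0$ is the pull-back of $\omega'$ by that map. This proves the first paragraph.

On the open orbit the vector of logarithms of the moduli is $\nabla G(p)$. So in logarithmic coordinates both the metric and $d\mu$ are given by the inverse of the Hessian of $G$. This Hessian is at least $L\sum\nu_i\otimes\nu_i$, which gives the estimates. They extend to $Y$ by continuity.
\end{proof}

The following notation stays in force.

$(x,z)$, $w$, $\TT^\sigma$, $T^\sigma$: the coordinates and tori of the simplex under discussion;

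$J$: the complex structure of $Y$;

$\Gamma\subset X$: the set where at least two of the $\zeta_i$ vanish;

$C$, $O(\cdot)$: constants and bounds independent of $t$ and $\e$.

\noindent
We always assume that $|t|$ is large and that $0<|\e|\leq|t|^{-B}$. The exponent $B$ is chosen after all the other constants.

\section{Torus fibrations}

We begin with a cover of a neighborhood of $\partial P$. Choose $\rho_{N+1}<e^{-5}$ so small that for every $p\in P$ the set $\{i:\ell_i(p)\leq4\rho_{N+1}\}$ is empty or a simplex. Put $\rho_k=\rho_{k+1}^A$ for $k\leq N$, where $A\geq2$ will be fixed in Proposition \ref{normal}. Put $\delta=\rho_1/100$ and $U=\{p\in P:\min\ell_i<\delta\}$. For a simplex $\sigma$ with $k$ elements let
\begin{align*}
Q_\sigma&=\{p\in P:\ \ell_j<3\rho_k\text{ for }j\in\sigma,\quad \ell_i>\tfrac13\rho_{k+1}\text{ for }i\notin\sigma\},\\
R_\sigma&=\{p\in U:\ \ell_j<\tfrac32\rho_k\text{ for }j\in\sigma,\quad \ell_i>\tfrac23\rho_{k+1}\text{ for }i\notin\sigma\}.
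\end{align*}
The $R_\sigma$ cover $U$: given $p$, take the largest $k$ for which $k$ of the numbers $\ell_i(p)$ are at most $\rho_k$. If $Q_\sigma$ meets $Q_\tau$, then one of the two simplices contains the other, because $3\rho_k<\frac13\rho_{k+1}$.

Let $\ell_*$ be a regularized minimum of the $\ell_i$. We require that it is a smooth function of the $\ell_i$, that it differs from $\min\ell_i$ by at most $\delta$, that it increases by $s$ when all its arguments do, and that it does not depend on those arguments which exceed the minimum by more than $2\delta$. Take smooth functions $\chi_0,\chi_1:\R\to[0,1]$ with $\chi_0=1$ on $(-\infty,2]$, $\chi_0=0$ on $[\frac52,\infty)$, $\chi_1=0$ on $(-\infty,\frac25]$ and $\chi_1=1$ on $[\frac12,\infty)$. Define on $U$ the cut-off functions
$$c_\sigma=\prod_{j\in\sigma}\chi_0\Big(\frac{\ell_j-\ell_*}{\rho_k}\Big)\prod_{i\notin\sigma}\chi_1\Big(\frac{\ell_i-\ell_*}{\rho_{k+1}}\Big).$$
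The closure of the support of $c_\sigma$ lies in $Q_\sigma$, and $c_\sigma=1$ on $R_\sigma$. The essential property is the following.
\begin{equation}\label{cut}
\text{\it On $R_\sigma$, each $c_\tau$ with $\tau\subset\sigma$ is a function of the $\ell_j-\ell_{j'}$, $j,j'\in\sigma$.}
\end{equation}
Indeed, there the factors of $c_\tau$ with $i\notin\sigma$ equal $1$, and $\ell_*$ involves only the $\ell_j$ with $j\in\sigma$. These differences are the components of the moment map of $T^\sigma$.

We shall use holomorphic maps of the form $\varphi(y)=y\cdot e^{\psi(y)}$, where $\psi$ is small and takes values in $\C^N$. Such a map preserves the toric orbits. In the chart of $\sigma$ it satisfies $\varphi^*W=w/F'$ and $\varphi^*\Theta=u\Theta$, with $F'$ and $u$ holomorphic. Call $\varphi$ {\it $\sigma$-normal} if $F'$ is invariant under $\TT^\sigma$ and $u$ is invariant under $T^\sigma$. Then $F'$ does not depend on $x$.

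\begin{prop}\label{normal}
If $A$ is large enough, then for large $|t|$ there are holomorphic maps $\varphi_p(y)=y\cdot e^{\psi_p(y)}$, $p\in U$, with the following properties. The map $\varphi_p$ is defined on the preimage under $\mu$ of a ball about $p$, of radius independent of $t$. It depends smoothly on $p$, and only through the numbers $c_\tau(p)$. Moreover:

{\rm(a)} $\psi_p$ and its derivatives of any fixed order, in $p$ and along the generators of $(\C^*)^N$, are $O(|t|^{-2})$.

{\rm(b)} For $p\in R_\sigma$ we have $\varphi_p=\varphi'_p\circ\varphi''_p$, with both factors as in {\rm(a)}. The maps $\varphi_p$ and $\varphi'_p$ are $\sigma$-normal, $\varphi'_p$ depends only on the differences $\ell_j(p)-\ell_{j'}(p)$ with $j,j'\in\sigma$, and $\varphi''_p$ commutes with $T^\sigma$.
\end{prop}
\begin{proof}
The simplices $\tau$ with $p\in\operatorname{supp}c_\tau$ form a chain. We start with the identity, go through the chain in increasing order, and for each $\tau$ compose on the right with two maps. We work over a ball about $p$ which lies in all these $Q_\tau$, and we shrink it by a fixed amount at each step. By Lemma \ref{metric} the larger domain contains all translates of the smaller one by $e^\psi$ with $|\psi|\leq1$. So Cauchy's estimates apply to logarithmic derivatives, and small logarithmic vector fields can be integrated.

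Let $\tau$ have $k$ elements and put $\Lambda=\rho_{k+1}^{-L}$, so that $\rho_k^L=\Lambda^{-A}$. Let $\varphi$ be the map built before $\tau$ is reached, and assume inductively that its $\psi$ is $O(\Lambda^{-A})$. Over $Q_\tau$ we have
$$|t|\leq\Lambda,\qquad |z_l|^{\pm1}\leq\Lambda^C,\qquad |x_j|\leq\Lambda^{C-A}.$$
In this proof the exponents $C$ depend only on $Y$ and on the family $f_t$. Writing $\varphi^*W=w/F'$, we get $F'-F_\tau=O(\Lambda^{C-A})$.

{\it The first map.} Let $\bar F$ be the average of $F'$ over $\TT^\tau$, and put $F_s=F'+s(\bar F-F')$. With the coefficients of (\ref{null}) and a fixed $j\in\tau$, put
$$\Xi=\alpha_0\,x_j\frac{\partial}{\partial x_j}+\sum_l\alpha_l\,z_l\frac{\partial}{\partial z_l},\qquad
V_s=\frac{\bar F-F'}{\alpha_0F_s-\Xi F_s}\;\Xi .$$
By (\ref{null}) the denominator is $1+O(\Lambda^{C-A})$ for $|s|\leq2$. So $V_s$ is a holomorphic logarithmic field of size $O(\Lambda^{C-A})$. It satisfies $(\partial_s+V_s)\log(w/F_s)=0$. Hence the inverse of its flow at time $s$ pulls $w/F'$ back to $w/F_s$. This inverse is the first map.

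{\it The second map.} Let $u\Theta$ be the pull-back of $\Theta$ after the first map has been applied. Then $u-1=O(\Lambda^{C-A})$. Let $\bar u$ be the average of $u$ over $T^\tau$. Write $T^\tau$ as a product of circles, with holomorphic generators $\xi_l$. Averaging over one circle after another, we get $u-\bar u=\sum g_l$, where $g_l$ has mean zero along the $l$-th circle. Put
$$h_l(y)=\frac1{2\pi}\int_0^{2\pi}\theta\,g_l(e^{\theta\xi_l}y)\,d\theta ,$$
so that $\xi_lh_l=g_l$. With $u_{s'}=u+s'(\bar u-u)$, the field $V'_{s'}=u_{s'}^{-1}\sum h_l\xi_l$ has size $O(\Lambda^{C-A})$, and the Lie derivative of $u_{s'}\Theta$ along it is $(u-\bar u)\Theta$. Hence the inverse of its flow at time $s'$ pulls $u\Theta$ back to $u_{s'}\Theta$. This inverse is the second map. It preserves $w$ and $z$.

We take the times $s,s'\in[0,1]$ to be fixed smooth functions of $c_\tau(p)$. Both are $0$ when $c_\tau=0$ and $1$ when $c_\tau=1$, and $s'=0$ unless $s=1$.

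Choose $A\geq2C$. The new $\psi$ is $O(\Lambda^{-A/2})=O(\rho_k^{L/2})$. This is $O(\rho_{k+1}^L)$, so the induction continues, and it is $O(|t|^{-2})$. All the estimates hold for complex times of modulus at most $2$, and the maps depend holomorphically on the times. So (a) follows from Cauchy's estimates.

Let $p\in R_\sigma$. Let $\varphi'_p$ be the composition of the maps belonging to simplices $\tau\subseteq\sigma$, and $\varphi''_p$ that of the later ones. Since $c_\sigma(p)=1$, the map $\varphi'_p$ is $\sigma$-normal. By (\ref{cut}) it depends only on the differences. Now suppose that a $\sigma$-normal map enters the step of some $\tau\supsetneq\sigma$. Then $F'$, $F_s$ and $V_s$ are $\TT^\sigma$-invariant. It follows that $u$, the $h_l$ and $V'_{s'}$ are $T^\sigma$-invariant, so both maps of this step commute with $T^\sigma$. The second map is nontrivial only when $s=1$, and then it preserves $w/\bar F$. So the outcome is again $\sigma$-normal. This proves (b).
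\end{proof}

We assemble these maps into one smooth map, independent of $\e$:
$$\Psi:\mu^{-1}(U)\to Y,\qquad \Psi(y)=\varphi_{\mu(y)}(y).$$
The auxiliary hypersurface is $H=\Psi^{-1}(X)$. Over $R_\sigma$ it has an equation
\begin{equation}\label{aux}
w=\e\,\widetilde F(z,p),\qquad p=\mu(y),
\end{equation}
where $\widetilde F$ and its derivatives of any fixed order are $O(|t|^C)$. In particular it is $T^\sigma$-invariant there.

\begin{lemma}\label{tame}
The hypersurface $X$ is smooth and $\Psi:H\to X$ is a diffeomorphism. The closed form $\omega=(\Psi^{-1})^*\omega_0$ on $X$ represents the restriction of the class of $P$. Outside $\Gamma$ it satisfies $\omega(v,Jv)>0$ for $v\neq0$, and
\begin{equation}\label{type}
|\omega(Jv,Jv')-\omega(v,v')|\leq|t|^{-1}\,\omega(v,Jv)^{1/2}\,\omega(v',Jv')^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
On $X$ we have $\prod h(\ell_i)\leq|\e||t|^C$, so $\min\ell_i<\delta/2$ if $B$ is large. Let $y'\in Y$ satisfy the latter inequality. Its preimages under $\Psi$ correspond to the fixed points of $p\mapsto\mu(\varphi_p^{-1}(y'))$ near $\mu(y')$. This map is a contraction, so there is exactly one preimage. The differential of $\Psi$ is
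$$d\Psi=d\varphi_p\circ(1+E),\qquad E(v)=\sum_l dp_l(v)\,Z_l ,$$
where the $Z_l=(d\varphi_p)^{-1}\partial\varphi_p/\partial p_l$ are logarithmic fields of size $O(|t|^{-2})$. The matrix $dp_l(Z_{l'})$ is small, so $1+E$ is invertible, with an inverse of the same form. Thus $\Psi$ is a diffeomorphism near $H$.

For fixed $p\in R_\sigma$, the hypersurface $(\varphi'_p)^{-1}(X)$ is $w=\e\bar F(z)$, where $\alpha_0\bar F-\Xi\bar F$ is close to $1$. So $d\bar F\neq0$ where $\bar F=0$, and $X$ is smooth. The class of $\omega$ is as stated because $\Psi$ is homotopic to the inclusion.

By Lemma \ref{metric}, $|E(v)|\leq C|t|^{-2}|v|$. Hence the complex structure $\tilde J=\Psi^*J=(1+E)^{-1}J(1+E)$ satisfies $|\tilde Jv-Jv|\leq C|t|^{-2}|v|$. This gives $\omega_0(v,\tilde Jv)\geq\frac12|v|^2$ and (\ref{type}). It remains to see that $|v|>0$ for nonzero vectors tangent to $H$ outside $\Psi^{-1}(\Gamma)$. Only points where exactly one $x_j$ vanishes are in question. There the null vectors are the multiples of $\partial/\partial x_j$. They annihilate $z$ and $p$ but not $w$, so by (\ref{aux}) they are not tangent to $H$.
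\end{proof}

Next we describe the reduced spaces. Say that $\sigma$ is {\it adapted} to $b\in\partial P$ if $R_\sigma$ contains all points of $U$ within a fixed small distance of $b$. We choose this distance so small that every $b$ has a simplex adapted to all points of $\partial P$ near $b$.

Let $\sigma=\{1,\dots,k\}$ be adapted to $b$, and let $1,\dots,N$ number the facets at its chosen vertex. We use the coordinates
$$\ell_j=a_j+r\quad(j\leq k),\qquad \eta=(\ell_{k+1},\dots,\ell_N),\qquad\vartheta=\arg z ,$$
where $r=\min\ell_j$, so that $\min a_j=0$. The vector $a$ records the moment map of $T^\sigma$. Put $v=L(\eta-\eta(b))$. Let $H_b$ be the part of $H$ over $R_\sigma$ where $a=a(b)$ and $|v|<2$. On $H_b$ the form
\begin{equation}\label{liou}
\lambda=L\,\langle p-b,d\theta\rangle=v\cdot d\vartheta+Lr\,d\arg w
\end{equation}
is a primitive of $L\omega_0$.

\begin{prop}\label{reduce}
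The functions $(v,\vartheta)$ identify $H_b/T^\sigma$ with $\{|v|<2\}\times T^{N-k}$. The form $\lambda$ descends to this quotient. So does the contraction of $\Psi^*\Omega|_{H_b}$ with a basis of generators of $T^\sigma$, which gives a closed $(N-k)$-form $\Upsilon$. One can normalize $\Omega$, independently of $b$ and $\sigma$, so that $\int_{T^{N-k}}\im\Upsilon=0$ and
$$\lambda=v\cdot d\vartheta+O(1/L),\qquad \pm\Upsilon=\bigwedge_l\big(d\vartheta-iQ\,dv\big)_l+O(1/L)$$
in $C^3$, uniformly in $b$. Here $Q$ is a constant matrix in a fixed compact set of positive definite symmetric matrices. Both forms depend continuously on $b$. They are smooth away from the image of $\Psi^{-1}(\Gamma)$.
\end{prop}
\begin{proof}
By the definition of $\mu$,
\begin{equation}\label{req}
\sum_{j\leq k}\log(a_j+r)+e(p)=2q\log|w| ,
\end{equation}
where the smooth function $e$ and its derivatives are $O(L)$. On $H$ we have $|w|\leq|\e|^{1/2}$. In this range (\ref{req}) gives $r^k\leq|w|^{2q}|t|^C$, and hence $r\leq|w|^{10}|t|^C$. The derivative of the left side of (\ref{req}) with respect to $\log r$ is $\sum r/(a_j+r)+O(Lr)$. Since one of the $a_j$ is zero, it lies between $1/2$ and $k+1$. The higher derivatives in $\log r$ and $\eta$ are $O(L)$, uniformly in $a$. So $\log r$ is a function of $\eta$ and $\log|w|$ whose derivatives of each order are bounded by a power of $L$. It follows that $r$ and $r\,d\arg w$ are of class $C^5$ in $(\eta,w)$, with all derivatives up to that order $O(|w||t|^C)$. They depend continuously on $a$, and they are smooth unless $w=0$ and two of the $a_j$ vanish.

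For fixed $a$, the values $(\eta,\vartheta,w)$ determine exactly one $T^\sigma$-orbit. By the implicit function theorem, equation (\ref{aux}) has a unique solution $w=w(\eta,\vartheta)$, whose $C^5$ norm is $O(|\e||t|^C)$. For large $B$ this proves the assertions about the quotient and about $\lambda$.

By Proposition \ref{normal}(b), the map $\varphi'_p$ is one and the same holomorphic map $\varphi'$ at all points of $H_b$. On the hypersurface $(\varphi')^{-1}(X)=\{w=\e\bar F(z)\}$ the pull-back of $\Theta/d\log W$ is the $T^\sigma$-invariant form
$$\pm u\;d\log x_2\wedge\dots\wedge d\log x_k\wedge\bigwedge_l d\log z_l ,$$
and there $u$ is a holomorphic function of $z$. The map $y\mapsto\varphi''_{\mu(y)}(y)$ sends $H_b$ equivariantly into this hypersurface. Let $z''$ be its $z$-component. After dividing the volume form by $i^n$, we find
$$\pm\Upsilon=u(z'')\bigwedge_l\frac{d\log z''_l}{i}.$$
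This form is closed.

The density $u$ and the exponent $\psi''_p$ of $\varphi''_p$ are $T^\sigma$-invariant, so they are holomorphic functions of $(z,w)$. For fixed $z$ they are defined on a disc $|w|<|t|^{-C}$, because their domain allows each $\ell_j$, $j\leq k$, to grow by a fixed amount. So their $w$-derivatives are $O(|t|^C)$. Along the graph $w=w(\eta,\vartheta)$, the functions $u-1$ and $\log(z''/z)$ are therefore $O(|t|^{-1})$ in $C^4$ for large $B$. Finally $\log|z|=\sum_{i\notin\sigma}\partial_\eta\ell_i\,\log h(\ell_i)$, so that $d\log|z|=(Q+O(1/L))\,dv+O(1/L)\,d\vartheta$ with
$$Q=\sum_{i\notin\sigma}\frac{\partial_\eta\ell_i\otimes\partial_\eta\ell_i}{\ell_i(b)+\delta}.$$This gives the estimate for $\Upsilon$.

It remains to adjust the phase. Choose the orientation for which $\varpi=(2\pi)^{k-1}\int_{T^{N-k}}\Upsilon$ is close to $(2\pi)^n$. For fixed $\sigma$ this number depends continuously on $b$. When $b$ is interior to a facet, it is the period of the volume form over the smooth torus $H_b\cap\{v=0\}$, so it is locally constant there. By continuity it is locally constant everywhere. Two simplices adapted to the same $b$ are nested, and for $b$ interior to a facet they give isotopic tori. Since $\partial P$ is connected, $\varpi$ is independent of all choices. We divide the volume form by $\varpi/|\varpi|=1+O(1/L)$.
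\end{proof}

The only differential equation we have to solve is the following one.

\begin{lemma}\label{ift}
Let $\lambda$ be a $1$-form and $\Upsilon$ a closed complex $m$-form on $\{|v|<2\}\times T^m$, with $\int_{T^m}\im\Upsilon=0$. Suppose that they are sufficiently $C^3$-close to $v\cdot d\vartheta$ and $\bigwedge(d\vartheta-iQ\,dv)_l$, where $Q$ lies in a given compact set of positive definite matrices. Then for $|c|\leq1$ there is a unique graph $v=v_c(\vartheta)$, with $v_c-c$ in a fixed small ball of $C^{1,1/2}$, on which
$$\lambda-c\cdot d\vartheta\ \text{ is exact},\qquad\im\Upsilon=0 .$$
The norms of $v_c-c$ and $\partial v_c/\partial c-1$ tend to zero with the distance of the forms from the model. The graphs are disjoint and cover $\{|v|\leq1/2\}\times T^m$. They depend continuously on the forms, and they are smooth wherever the forms are.
\end{lemma}
\begin{proof}
To $v\in C^{1,1/2}(T^m,\R^m)$ assign the restrictions of $d\lambda$ and $\im\Upsilon$ to its graph, together with the mean value of the restriction of $\lambda$. The first two are exact forms of class $C^{0,1/2}$, and the third lies in $\R^m$. We seek the preimage of $(0,0,c)$. For the model forms the constant $c$ is a solution, and the derivative there is
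$$\dot v\longmapsto\big(d(\dot v\cdot d\vartheta),\ -\operatorname{div}(Q\dot v)\,d\vartheta_1\wedge\dots\wedge d\vartheta_m,\ \text{mean of }\dot v\big).$$
By Hodge theory on the flat torus this is an isomorphism onto the space of such triples. The map defined by the given forms is $C^1$-close to the model map. The inverse function theorem now gives $v_c$, its uniqueness, the continuity and the estimates. For each $\vartheta$ the map $c\mapsto v_c(\vartheta)$ is $C^1$-close to the identity, so the graphs are disjoint and cover. The first order system $d\lambda=\im\Upsilon=0$ has injective symbol, so elliptic regularity applies.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $Y$ be a smooth projective toric variety of dimension $n+1$, with a K\"ahler class whose moment polytope is $P$, and let $f_t$ be regular. Let $\mathcal N\subset\partial P$ be a neighborhood of the $(n-1)$-skeleton. There are $t_0$ and $B$ such that, for $|t|\geq t_0$ and $0<|\e|\leq|t|^{-B}$, the hypersurface $X=\{\prod\zeta_i=\e f_t\}$ carries a holomorphic volume form $\Omega$, a smooth closed $2$-form $\omega$ and a continuous surjection
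$$\pi:X\to\partial P\simeq S^n$$
with the following properties.

{\rm(i)} Every fiber is connected and meets $\Gamma$ in a set of dimension at most $n-2$. The rest of the fiber is dense in it and is a smooth $n$-manifold, on which $\omega=0$, $\im\Omega=0$, and $\re\Omega$ is a volume form.

{\rm(ii)} Every fiber disjoint from $\Gamma$ is an $n$-torus. Over the interior of each facet, $\pi$ is a smooth bundle of such tori.

{\rm(iii)} The form $\omega$ represents the restriction of the given class. On $X\setminus\Gamma$ it tames the complex structure and satisfies {\rm(\ref{type})}. It is K\"ahler over $\partial P\setminus\mathcal N$.
\end{thm}
\begin{proof}
Let $b\in\partial P$ and let $\sigma$ be adapted to $b$. Apply Lemma \ref{ift} with $c=0$ to the forms of Proposition \ref{reduce}, and let $\LL_b\subset H_b$ be the preimage of the resulting graph. (If $k=N$, it is a single orbit.) The graphs with $c\neq0$ give the sets $\LL_{b'}$ with $a(b')=a(b)$ and $\eta(b')=\eta(b)+c/L$.

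The set $\LL_b$ does not depend on $\sigma$. Indeed, let $\tau\subset\sigma$ both be adapted to $b$, and take the set built from $\sigma$. It is $T^\tau$-invariant and lies in the level set of the moment map of $T^\tau$ through $b$. Its quotient by $T^\tau$ is a graph over the torus with angles $\vartheta$ and $\arg x_j$, $j\in\sigma\setminus\tau$. Along this graph $L(p-b)$ is small in $C^{1,1/2}$, since its components are $Lr$ and $v$. The form (\ref{liou}), which does not depend on the chart, is exact on it, and $\im\Psi^*\Omega$ vanishes on the set. By the uniqueness in Lemma \ref{ift}, this is the set built from $\tau$.

On $\LL_b$ we have $|\mu-b|=o(1/L)$. So near any point of $H$ all the relevant $\LL_b$ can be described by a single simplex. Those with different values of $a$ are disjoint, and those with the same $a$ partition that level by Lemma \ref{ift}. Hence the $\LL_b$ partition $H$. The graphs depend continuously on $b$, and $(a,\eta,\vartheta)$ are local topological coordinates on $H/T^\sigma$. So the map $\pi$ with fibers $\Psi(\LL_b)$ is continuous.

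The set $\LL_b$ is a family of $T^\sigma$-orbits over a torus, so it is connected. The orbits are free exactly outside $\Psi^{-1}(\Gamma)$, and there $\LL_b$ is smooth. On this smooth part $\omega_0=0$, because the moment map of $T^\sigma$ is constant and $d\lambda$ vanishes on the graph. The form $\Psi^*\Omega$ is real and nowhere zero on it, because the same is true of $\Upsilon$ on the graph.

The orbits which are not free have dimension at most $k-2$. They lie over points of the graph where $w=0$, that is, where $\bar F(z'')=0$. The map $z''$ embeds the graph as a totally real $C^1$ torus of maximal dimension, and $d\bar F\neq0$ on $\{\bar F=0\}$. So these points lie locally in a $C^1$ hypersurface of the graph. Thus the free orbits are dense in $\LL_b$, and the others form a set of dimension at most $(N-k-1)+(k-2)=n-2$. This proves (i).

Number the indices so that $a_1=0$. If $\LL_b$ misses $\Psi^{-1}(\Gamma)$, then $x_2,\dots,x_k$ do not vanish on it, and their arguments together with $\vartheta$ identify it with $T^n$. This is the case when $b$ is interior to a facet, since then $a_2,\dots,a_k>0$. There the data are smooth in $b$, and (ii) follows.

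Most of (iii) is Lemma \ref{tame}. For the last assertion choose $\rho_{N+1}$ small in terms of $\mathcal N$. Then, near a point of $\partial P\setminus\mathcal N$ in the $j$-th facet, $c_{\{j\}}=1$ and all other cut-off functions vanish. There $\Psi$ is holomorphic, so $\omega$ has type $(1,1)$.
\end{proof}

\begin{cor}
The conclusions of Theorem \ref{main} hold for the following hypersurfaces.

{\rm(a)} The members $\prod\zeta_i=\e f$ of a pencil, for a fixed regular $f$ and all small $\e\neq0$. The relative error in {\rm(\ref{type})} is then $|\e|^{1/B}$. In particular this applies to the Fermat pencil in every dimension.

{\rm(b)} The families $t^{\lambda(0)}x^{\{0\}}=\sum_{m\neq0}t^{\lambda(m)}x^m$ of \cite{Z}, for large $|t|$, once the central exponent $\lambda(0)$ is large enough in terms of the other exponents.
\end{cor}
\begin{proof}
For (a) take $t=|\e|^{-1/B}$. For (b) take $\e=t^{-\lambda(0)}$. The right side is regular for large $|t|$ because the exponents lie in the interior of a secondary cone, see \cite[Ch.~10]{GKZ}.
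\end{proof}

\section{Monodromy}

Gross conjectured that the monodromy around a boundary divisor at a large complex structure limit is a translation along the fibers \cite{G1}. Zharkov proved this for his topological fibrations \cite[Theorem 4.2]{Z}. His argument adapts to the loop around $\e=0$, and the translation now preserves $\omega$. We fix $t$ and write $X_\e$, $H_\e$ to show the dependence on $\e$.

\begin{thm}
There is a smooth family of diffeomorphisms $D_s:X_\e\to X_{e^{is}\e}$, $s\in\R$, with $D_0$ the identity, which respect the forms $\omega$. The monodromy $D_{2\pi}$ preserves every fiber of $\pi$. It acts on the fiber over $b$ as an element of $T^\sigma$, where $\sigma$ is any simplex adapted to $b$. In particular it is a translation on each torus fiber.
\end{thm}
\begin{proof}
Since $\Psi$ does not depend on $\e$, we may work with the $H_\e$. Put
$$D_s(y)=y\cdot\exp\Big(is\sum_j\frac{\partial\ell_*}{\partial\ell_j}(\mu(y))\,\nu_j\Big).$$
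This map fixes $p$ and shifts $\theta$ by a gradient in $p$, so it preserves $\omega_0$. Over $R_\sigma$ only the indices $j\in\sigma$ occur in the sum. Their coefficients add up to $1$ and depend only on $a$. So $D_s$ fixes $z$ and multiplies $w$ by $e^{is}$. By (\ref{aux}) it maps $H_\e$ to $H_{e^{is}\e}$. For $s=2\pi$ it fixes $w$, and so it acts on each level set of $a$ by a single element of $T^\sigma$. The set $\LL_b$ lies in such a level set and is $T^\sigma$-invariant.
\end{proof}

\section{The Ricci-flat metric}

Let $f$ be independent of $t$, and let $\omega_{CY}$ be the Ricci-flat form on $X_\e$ in the class of a fixed ample line bundle on $Y$. We fix $t$ and let $\e\to0$. Put $S=\log(1/|\e|)$.

Let $x_1,\dots,x_N$ be the coordinates at a vertex of $P$, and put
$$\xi=-S^{-1}(\log|x_2|,\dots,\log|x_N|),\qquad \Sigma=\Big\{\xi\in\R^n:\ \xi_j>0,\ \sum\xi_j<1\Big\}.$$
Over a compact subset of $\Sigma$, the part of $X_\e$ with $|x_1|<1$ has $x_2,\dots,x_N$ as coordinates. The simplices $\Sigma$, one for each vertex, are the open top-dimensional faces of the essential skeleton. We use two known facts.

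First, the normalized Calabi-Yau measure converges to a multiple of Lebesgue measure on the union of these simplices \cite{BJ}. Second, each $\Sigma$ has an open subset $\Sigma^0$ of full measure, carrying a smooth function $\phi$ with positive definite Hessian, such that
\begin{equation}\label{li}
S\,\omega_{CY}-i\partial\bar\partial\big(S^2\phi(\xi)\big)\to0 .
\end{equation}
The convergence holds with all derivatives in the coordinates $\log x_j$, uniformly over compact subsets of $\Sigma^0$. This is the metric asymptotics behind Li's theorem. It is proved in \cite{L1} under a comparison hypothesis, which is supplied by \cite{L2} together with \cite{BL}.

\begin{thm}\label{ricci}
Let $\kappa>0$. For all small $\e\neq0$ there are a smooth closed $2$-form $\omega$ on $X_\e$, taming the complex structure outside $\Gamma$, and a continuous surjection $\pi:X_\e\to\partial P$ which satisfy {\rm(i)} and {\rm(ii)} of Theorem \ref{main}, such that $\omega=\omega_{CY}$ on an open union of torus fibers of normalized Calabi-Yau measure at least $1-\kappa$.
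\end{thm}
\begin{proof}
We modify the fibration of Theorem \ref{main} near each vertex of $P$. Where $\ell_1,\dots,\ell_N<\delta$ all cut-off functions are constant. So $\Psi$ is a fixed holomorphic map there. Its exponent $\psi$ vanishes at the origin, since the coefficients of $V_s$ and $V'_{s'}$ do. Over compact subsets of $\Sigma$ it is therefore the identity up to a positive power of $|\e|$, and (\ref{li}) holds on $H$ as well.

In this region $H$ is $\{w=\e\bar F\}$ with $\bar F$ constant, and the fibers are the orbits of $T^n=T^\sigma$. They are special Lagrangian for every invariant K\"ahler form. The moment map is $\beta=(\ell_2-\ell_1,\dots,\ell_N-\ell_1)$. On the ball $D=\{|\beta|\leq\delta/3\}$ the symplectic potential of $\omega_0|_H$, whose gradient is $-S\xi$, equals
$$G_\e(\beta)=G(p)-\ell_1\log|\e\bar F|=S\,\Phi(\beta)+O(1),\qquad\Phi(\beta)=\sup_{\xi\in\Sigma}\langle-\beta,\xi\rangle .$$
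Here we used that $\ell_1=\Phi(\beta)+r$ and that $r$ is bounded by a positive power of $|\e|$.

Choose a fine cubical grid. Let $K\subset\Sigma^0$ be a finite union of slightly shrunken closed cubes of the grid, whose interior has more than $1-\kappa/2$ of the measure of $\Sigma$. Choose an open convex set $\Sigma'\Subset\Sigma$ containing $K$. There is a smooth function $\tilde\phi$ on $\Sigma'$, bounded below, with positive definite Hessian and gradient onto $\R^n$, whose Hessian near $K$ is a small constant multiple of that of $\phi$. To construct it, write a piecewise linear convex function whose domains of linearity are the grid cubes as a maximum of affine functions. To each of these add the same small multiple of a smooth strictly convex function, chosen equal to $\phi$ near the shrunken cube if that cube belongs to $K$. Then take a regularized maximum, and add a convex barrier for $\Sigma'$ which vanishes near $K$.

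The Legendre transform $\tilde\phi^*(\beta)=\sup(\langle-\beta,\xi\rangle-\tilde\phi(\xi))$ is at most $\Phi(\beta)-c|\beta|+C$ for some $c>0$. For a small fixed $\gamma>0$ put
$$G'_\e(\beta)=S\big(\gamma\,\tilde\phi^*(\beta/\gamma)+\sqrt\gamma\big).$$
For large $S$ we have $G'_\e<G_\e-1$ near $\partial D$. Near the set $-\gamma\nabla\tilde\phi(K)$, where $|\beta|=O(\gamma)$, we have $G'_\e>G_\e+1$. A regularized maximum of $G_\e$ and $G'_\e$ is thus the symplectic potential of an invariant K\"ahler form $\omega'$ on the same part of $H$. It agrees with $\omega_0$ near the boundary of that part. Over a neighborhood of $K$ it equals $c'\,i\partial\bar\partial(S\phi(\xi))$. The constant $c'>0$ is independent of $\e$ and may be taken the same at all vertices. From now on $\beta$ denotes the moment map of $\omega'$.

Over a slightly enlarged cube of $K$ the form $c'\omega_{CY}-\omega'$ is exact, because the line bundle is trivial on the chart. By (\ref{li}) it is $o(1/S)$ with all derivatives. The cube has size $O(S)$ in the coordinates $\log|x_j|$. Contracting it radially to its central torus, we obtain a primitive $\alpha$ which is $o(1)$ with all derivatives. Let $\chi(\xi)$ be a cut-off function supported in the enlarged cubes and equal to $1$ near $K$. Since $d\chi=O(1/S)$, the closed form
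$$\omega''=\omega'+d(\chi\alpha)$$
differs from $\omega'$ by $o(1/S)$ with all derivatives, while the eigenvalues of $\omega'$ there are comparable to $1/S$. So $\omega''$ is taming. It equals $c'\omega_{CY}$ over a neighborhood of $K$.

Around each orbit $\beta=\beta_0$ over a neighborhood of the support of $\chi$, apply Lemma \ref{ift} with $v=S(\beta-\beta_0)$, a local primitive of $S\omega''$, and the volume form. It gives a unique nearly flat special Lagrangian torus through each point. By uniqueness these tori form one smooth foliation, and they are the orbits away from the support of $\chi$. We label each torus by the mean value of $\beta$ on it. By the estimates of the lemma this is a diffeomorphism from the space of tori over $D$ onto $D$, and near $\partial D$ it is the old label. Finally we transport everything by $\Psi$ and divide the $2$-form by $c'$. The union of the tori which meet the interior of the preimage of $K$ has measure at least $1-\kappa$ for small $\e$.
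\end{proof}

\begin{remark}
The class of the form in Theorem \ref{ricci} is $1/c'$ times the class of $P$. We do not claim that it equals the class of $\omega_{CY}$. Nor do we claim anything about the Ricci-flat metric near the singular fibers.
\end{remark}

\end{document}
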